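\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lettrine}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rT}{{}^{\mathrm t}}

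\title{Siegel Modular Forms and Rational Curves Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that all congruences modulo $p$ among Siegel modular forms of given
degree and weight are detected by one explicit map to elliptic modular forms of
level one. It follows that the moduli space of principally polarized abelian
varieties contains a Zariski dense set of polynomial curves, in every dimension
and every positive characteristic. In particular, the analog of Lang's
conjecture fails for Siegel modular varieties, and no level structure makes them
algebraically hyperbolic, even outside a proper closed subset. For families of
curves we prove an inequality in the opposite direction, which is uniform
in~$p$.

\smallskip\noindent
\textbf{MSC 2020: Primary 11F46, 14G35; Secondary 11F33, 14G17, 14H10}
\end{abstract}

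\bigskip

\lettrine[lines=2]{F}{ix} a prime $p$. Richter and Westerholt-Raum~\cite{RR}
proved that a Siegel modular form of any degree vanishes modulo~$p$ once finitely
many explicit Fourier coefficients do. Their argument descends, one degree at a
time, to Sturm's theorem for elliptic modular forms. Over $\CC$ one can reach
degree one in a single step. Following Poor and Yuen~\cite{PY}, one restricts a
form $F$ to the curve $\tau\mapsto L\tau$, where $L$ is a positive definite
integral matrix. The price is that the level of $F(L\tau)$ grows with~$L$, and
with it the genus of the underlying modular curve.

We show that modulo $p$ this price need not be paid. Let $\cL$ be the set of
positive definite symmetric integral $g\times g$ matrices whose determinant is a
power of~$p$. For $L\in\cL$ with elementary divisors $d_1\mid\dots\mid d_g$, and
for a Siegel modular form $F$ with Fourier coefficients $c(T)$, put
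\[
  w(L):=d_1+\dots+d_g,\qquad F[L]:=\sum_T c(T)\,q^{\tr(TL)} .
\]

\begin{maintheorem}\label{thm:forms}
Let $F$ be a Siegel modular form of degree $g\ge2$, level one and weight $k\ge1$,
whose Fourier coefficients are rational and $p$-integral.
\begin{enumerate}[label=\upshape(\alph*)]
\item For every $L\in\cL$, the reduction of $F[L]$ is an elliptic modular form
modulo $p$ of level one and weight $k\,w(L)$.
\item There is an explicit $L\in\cL$, depending only on $g$, $k$ and $p$, such
that $F[L]\equiv0\pmod p$ implies $F\equiv0\pmod p$. For fixed $g$, the number
$w(L)$ is bounded by a polynomial in $k$ and~$p$.
\end{enumerate}
\end{maintheorem}

The main consequence is geometric. Let $K:=\overline{\FF}_p$, and let $A_g(N)$ be
the Siegel modular variety of degree $g$ and full level $N$ over~$K$. Write
$Y(N):=A_1(N)$.

\begin{maintheorem}\label{thm:dense}
Let $g\ge2$ and $p\nmid N$. There are non-constant morphisms
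$\iota_L\colon Y(N)\to A_g(N)$, indexed by $L\in\cL$, the union of whose images
is Zariski dense.
\begin{enumerate}[label=\upshape(\alph*)]
\item For $N=1$ they are defined over $\FF_p$. Hence the points of $A_g(1)$ with
values in the polynomial ring $\FF_p[j]$ are Zariski dense.
\item Let $N\ge3$ and let $W\subsetneq A_g(N)$ be closed. Then there are
unramified $\iota_L$ of arbitrarily large degree whose image is not contained
in~$W$.
\end{enumerate}
\end{maintheorem}

Degrees are taken with respect to the Hodge line bundle. Over $\CC$, the maps from
a fixed curve to $A_g(N)$ have bounded degree by Faltings' theorem~\cite{Fa}.
Moreover, Lang conjectured that the rational curves on a complex variety of
general type are never Zariski dense.

\begin{maincorollary}\label{cor:lang}
Let $g\ge2$, $N\in\{3,4,5\}$, $(g,N)\ne(2,3)$ and $p\nmid N$. A smooth projective
toroidal compactification of $A_g(N)$ is of general type, and its rational curves
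are Zariski dense.
\end{maincorollary}

For families of curves, sufficient ramification along the boundary rules out such
behavior. A node of a fiber has \emph{thickness} $m$ if the total space is given
there by $xy=t^m$.

\begin{maintheorem}\label{thm:curves}
Let $B$ be a smooth projective curve of genus $b$ over $K$. Let $X\to B$ be a
stable curve of genus $g\ge2$ with smooth generic fiber and non-zero
Kodaira--Spencer class. Suppose that its singular fibers have $n$ nodes in total,
all of thickness at least~$4$. Then
\begin{equation*}
  \omega_{X/B}^2\le 16\,(g-1)^2\max\{0,\,2b-2\}+32\,n .
\end{equation*}
In particular:
\begin{enumerate}[label=\upshape(\alph*)]
\item If all nodes have thickness greater than $160$, then $b\ge2$.
\item If $g$ exceeds an absolute constant, then there is a closed subset
$W\subsetneq M_g$, depending only on $g$ and $p$, such that $b\ge2$ and
$\omega_{X/B}^2\le60\,(g-1)^2(2b-2)$ whenever the generic fiber lies outside~$W$.
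\end{enumerate}
\end{maintheorem}

\noindent\textit{Remarks.}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Serre~\cite{Se} showed that forms on $\Gamma_0(p^e)$ are $p$-adic forms of
level one. Theorem~\ref{thm:forms}(a) is an instance of this principle with an
explicit weight.

\item Lang's conjecture has long been known to fail in characteristic $p$, for
instance for inseparable covers of projective space (see~\cite{Ga}). On Siegel
modular varieties, Moret-Bailly~\cite{MB} found rational curves in the
supersingular locus, and Alexandre~\cite{Al} studied how much hyperbolicity
survives. Our curves are generically ordinary. Their closest predecessors arise
from partial Frobenius maps on Hilbert modular surfaces (see
Shepherd-Barron~\cite{SB2}), and the idea of applying unequal powers of Frobenius
comes from there.

\item Szpiro~\cite{Sz} proved $\omega_{X/B}^2\le4g(g-1)(2b-2+s)$ for non-zero
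Kodaira--Spencer class, where $s$ counts the singular fibers. The point of
Theorem~\ref{thm:curves} is that the cost of a node is independent of~$g$. Over
$\CC$, a stronger bound follows from Miyaoka's inequality~\cite{Mi}, which is not
available in characteristic~$p$. Our proof follows Reider's method~\cite{Re}.

\item These results have limits. Theorem~\ref{thm:forms} uses the numerical bound
of~\cite{RR} and does not improve it. The abelian varieties in
Theorem~\ref{thm:dense} are isogenous to powers of an elliptic curve.
Theorem~\ref{thm:curves} says nothing about thinner nodes, so it does not decide
whether $M_g$ is uniruled in characteristic~$p$.
\end{enumerate}

Section~\ref{sec:prelim} collects the results that we quote.
Section~\ref{sec:restrictions} constructs the maps $\iota_L$ and proves
Theorem~\ref{thm:forms}. Theorem~\ref{thm:dense} and Corollary~\ref{cor:lang}
follow in Section~\ref{sec:dense}, and Section~\ref{sec:curves} is devoted to
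Theorem~\ref{thm:curves}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Siegel modular forms modulo $p$}\label{sec:siegel}

Our reference is~\cite[Chapters III--V]{FC}. Let $\cA_g$ be the stack of
principally polarized abelian schemes of relative dimension $g$, and let $\lambda$
be the determinant of its Hodge bundle. A modular form of weight $k$ over $\FF_p$
or $K$ is a section of $\lambda^k$. For $g=1$ it is required to be regular at the
cusp. A classical form with $p$-integral rational Fourier coefficients reduces to
a form over~$\FF_p$.

Every form $F$ has a Fourier expansion $\sum_T c(T)q^T$, indexed by positive
semi-definite half-integral matrices, and this expansion is non-zero if $F\ne0$.
It computes the values of $F$ on degenerating abelian varieties as follows. Let
$A=\Gm^g/Y$ be a principally polarized Mumford quotient over $K((q))$. Suppose
that, in some basis of $Y$, its period pairing is
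\[
  (y,y')\longmapsto q^{\rT yLy'}
\]
with $L$ positive definite. The polarization turns this basis into a basis of
characters $t_1,\dots,t_g$. The value of $F$ at $A$, trivialized by
$\bigwedge_i dt_i/t_i$, is then $F[L]$.

We use symplectic level structures with respect to a fixed $N$-th root of unity.
The variety $A_g(N)$ is irreducible and finite over $A_g(1)$. A power of $\lambda$
extends to an ample line bundle on the minimal compactification of $A_g(1)$. For
$N\ge3$ there are smooth projective toroidal compactifications over
$\ZZ[\zeta_N,1/N]$.

The Sturm bound~\cite[Theorem I]{RR} has the following consequence. If $F$ is as
in Theorem~\ref{thm:forms} and $F\not\equiv0\pmod p$, then
\begin{equation}\label{eq:sturm}
  c(T)\not\equiv0\pmod p
  \quad\text{for some $T$ with}\quad
  \tr T\le g\Big(\frac43\Big)^g\frac{k}{16}.
\end{equation}

\subsection{Stable curves and vector bundles}\label{sec:stable}

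Let $X\to B$ be a non-isotrivial stable curve of genus $g\ge2$ over a smooth
projective curve, with smooth generic fiber. Let $\delta$ be the sum of the
thicknesses of all nodes. Then $\omega_{X/B}$ is nef and
$\omega_{X/B}^2>0$ by~\cite{Sz}. Furthermore,
\begin{equation}\label{eq:slope}
  \omega_{X/B}^2=12\deg\lambda-\delta
  \qquad\text{and}\qquad
  \omega_{X/B}^2\ge\frac{g-1}{2g+1}\,\delta\ge\frac{\delta}{5}.
\end{equation}
The inequality is that of Cornalba--Harris and Xiao. It was proved in every
characteristic by Moriwaki~\cite{Mo}.

Bakker and Grushevsky~\cite{BG} showed that the slope of the effective cone of
$\overline{\cM}_g$ over $\CC$ tends to zero with~$g$. We only need that, for all
large $g$, there is an $a\ge1$ such that $\lambda^a(-a\Delta)$ has a non-zero
section. Here $\Delta$ is the total boundary.

Finally, we use Bogomolov's theorem in characteristic $p$, due to
Shepherd-Barron~\cite[Theorem~1]{SB1}. Let $V$ be a vector bundle of rank two on a
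smooth projective surface over $K$ with $c_1(V)^2>4c_2(V)$. Then, for some
$e\ge0$, its pullback $V^{(e)}$ under the $e$-th power of Frobenius fits into an
exact sequence
\begin{equation}\label{eq:bogomolov}
  0\longrightarrow\cO(M)\longrightarrow V^{(e)}\longrightarrow\cI(D)
  \longrightarrow0 .
\end{equation}
Here $\cI$ is an ideal of finite colength and $M-D$ lies in the positive cone. In
particular, $M-D$ has positive degree on the fibers of any fibration of the
surface over a curve.

\section{Restrictions of Siegel modular forms}\label{sec:restrictions}

Let $E$ be an elliptic curve over an $\FF_p$-scheme. For a power $d$ of $p$, let
$E^{(d)}$ be the corresponding Frobenius twist. We first put a principal
polarization on a product of such twists.

Let $L\in\cL$ and $J:=\diag(d_1,\dots,d_g)$. Write $L=U_1JU_2$ with
$U_1,U_2\in\SL_g(\ZZ)$. Replacing $L$ by $\rT U_2^{-1}LU_2^{-1}$ changes neither
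$w(L)$ nor $F[L]$. After this replacement $d_j$ divides the entry $l_{ij}$, and so
by symmetry
\begin{equation}\label{eq:normal}
  \max\{d_i,d_j\}\mid l_{ij}\qquad\text{for all $i,j$.}
\end{equation}
We fix one representative with this property in each $\SL_g(\ZZ)$-class, and use
it in all constructions attached to that class.

\begin{lemma}\label{lem:polarization}
Assume~\eqref{eq:normal}. Put $A_L(E):=E^{(d_1)}\times\dots\times E^{(d_g)}$, and
let $\alpha\colon E^g\to A_L(E)$ be the product of the relative Frobenius maps.
There is a principal polarization $\mu$ of $A_L(E)$, functorial in $E$, whose
pullback under $\alpha$ is the polarization of $E^g$ given by the matrix~$L$.
\end{lemma}

\begin{proof}
Identify each elliptic curve with its dual, so that the dual of Frobenius is
Verschiebung. Let $\phi_{ij}\colon E^{(d_j)}\to E^{(d_i)}$ be the iterated
Frobenius if $d_j\le d_i$, and the iterated Verschiebung otherwise. Define $\mu$
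by the matrix
\[
  \mu_{ij}:=\frac{l_{ij}}{\max\{d_i,d_j\}}\;\phi_{ij}.
\]
The dual of $\phi_{ij}$ is $\phi_{ji}$, so $\mu$ is symmetric. The composite
\[
  E\longrightarrow E^{(d_j)}\xrightarrow{\ \phi_{ij}\ }E^{(d_i)}
  \longrightarrow E
\]
of Frobenius, $\phi_{ij}$ and Verschiebung is multiplication by
$\max\{d_i,d_j\}$. Hence $\alpha^\vee\mu\alpha=L$. Ampleness can be checked after
pullback by an isogeny, so $\mu$ is a polarization. Finally,
$\deg\alpha=\det L$, while $L$ has degree $(\det L)^2$ on $E^g$. Therefore
$\deg\mu=1$.
\end{proof}

The lemma includes supersingular $E$. It therefore defines a morphism
$\iota_L\colon\cA_1\to\cA_g$ over~$\FF_p$.

\begin{proposition}\label{prop:pullback}
We have $\iota_L^*\lambda=\lambda^{w(L)}$. If $F$ is a modular form of degree $g$
and weight $k$ over $\FF_p$ or $K$, then $\iota_L^*F$ is an elliptic modular form
of weight $k\,w(L)$ with $q$-expansion $F[L]$.
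\end{proposition}

\begin{proof}
The Hodge bundle of $E^{(d)}$ is the $d$-th power of that of $E$. This gives the
first claim.

Now let $E=\Gm/q^{\ZZ}$ be the Tate curve. Then $A_L(E)=\Gm^g/Y$, where
$y\in Y=\ZZ^g$ is embedded as $(q^{d_iy_i})_i$. The isogeny $\alpha$ lifts to the
map $(t_i)\mapsto(t_i^{d_i})$ of tori, which carries the period lattice of $E^g$
isomorphically onto~$Y$. The polarization $L$ of $E^g$ has period pairing
$q^{\rT yLy'}$. Since it is the pullback of $\mu$, the polarization $\mu$ has the
same period pairing.

The map from $Y$ to the character group induced by $\mu$ is $J^{-1}L$, which has
determinant one. So the trivialization of $\lambda$ in Section~\ref{sec:siegel} is
$\bigwedge_i dt_i/t_i$, and it corresponds to $(dt/t)^{\otimes w(L)}$ on~$E$. Thus
the $q$-expansion of $\iota_L^*F$ is $F[L]$. It has no negative powers of~$q$.
\end{proof}

The next lemma provides a matrix for which the leading terms cannot cancel.

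\begin{lemma}\label{lem:separate}
Let $\sigma\ge0$, and let $z$ be a power of $p$ with $z>8\sigma$ and $z\ge4g$. Put
\[
  x:=z^{2^{g+1}},\qquad u_j:=z^{2^j}\quad(2\le j\le g).
\]
Let $U$ be the matrix with first row $(x,u_2,\dots,u_g)$, all diagonal entries
equal to $x$, and zeros elsewhere. Then $L:=\rT UU$ belongs to $\cL$. If a form
$F$ over $K$ has a non-zero Fourier coefficient of trace at most $\sigma$, then
$F[L]\ne0$.
\end{lemma}

\begin{proof}
We have $\det L=x^{2g}$, so $L\in\cL$. The operator norm of $x^{-1}U-I_g$ is at
most $g/z\le\frac14$. Hence
\[
  \tfrac12x^2\tr T\le\tr(TL)\le2x^2\tr T
  \qquad\text{for all $T\ge0$.}
\]
Every $T$ that minimizes $\tr(TL)$ subject to $c(T)\ne0$ therefore satisfies
$\tr T\le4\sigma$. It suffices to show that there is only one such~$T$.

Let $S=(s_{ij})$ be the difference of two of them. Then
\[
  0=\tr(SL)=(\tr S)\,x^2+\sum_{j\ge2}2s_{1j}\,xu_j+\sum_{j\ge2}s_{jj}\,u_j^2
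  +\sum_{2\le i<j}2s_{ij}\,u_iu_j .
\]
The numbers $x^2$, $xu_j$, $u_j^2$ and $u_iu_j$ are distinct powers of~$z$. Their
coefficients are integers of absolute value at most $8\sigma<z$, because
$|2t_{ij}|\le t_{ii}+t_{jj}$ for $T\ge0$. If some coefficient were non-zero, then
the one at the lowest power of $z$ would be divisible by $z$, which is impossible.
So all of them vanish, and $S=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Part~(a) is Proposition~\ref{prop:pullback}, applied to the reduction of~$F$. For
part~(b), take for $\sigma$ the bound in~\eqref{eq:sturm}, and apply
Lemma~\ref{lem:separate} with the least admissible~$z$. Then
$z\le p\,(8\sigma+4g)$ and $w(L)\le g\det L=g\,x^{2g}$.
\end{proof}

\section{Curves on Siegel modular varieties}\label{sec:dense}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $(P,Q)$ be a symplectic basis of $E[N]$. Both $\alpha$ and $L$ are invertible
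on $N$-torsion, and $\alpha^\vee\mu\alpha=L$. Hence the points
\[
  \alpha(P\otimes e_i),\qquad\alpha(Q\otimes L^{-1}e_i)\qquad(1\le i\le g)
\]
form a symplectic basis of $A_L(E)[N]$. This lifts $\iota_L$ to a morphism
$Y(N)\to A_g(N)$. It is non-constant, since the family degenerates at the cusps.
For $N=1$ it is a morphism of coarse spaces over $\FF_p$ whose source is the
$j$-line.

Let $W\subsetneq A_g(N)$ be closed. Its image in $A_g(1)$ is a proper closed
subset, so some non-zero modular form $F$ over $K$ vanishes on it. The Fourier
expansion of $F$ is non-zero. By Lemma~\ref{lem:separate} there is an $L\in\cL$
with $F[L]\ne0$, and then $\iota_L^*F\ne0$ by Proposition~\ref{prop:pullback}. So
the image of $\iota_L$ is not contained in~$W$. This proves density and part~(a).

Let $N\ge3$. Dividing $L$ by $d_1$ merely replaces $q^{d_1}$ by $q$ in $F[L]$, so
we may assume that $d_1=1$. Then $E$ is a direct factor of $A_L(E)$. The
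Kodaira--Spencer map of the universal elliptic curve vanishes nowhere, so
$\iota_L$ is unramified.

The identity $\iota_L^*\lambda=\lambda^{w(L)}$ extends over the cusps, because the
product of Frobenius twists extends to a semi-abelian scheme. The degree of
$\iota_L$ is therefore a fixed positive multiple of $w(L)$. For any constant $C$,
only finitely many classes satisfy $w(L)\le C$, since their determinants are
bounded. Adding the corresponding curves to $W$ leaves it a proper closed subset.
The matrix found above then satisfies $w(L)>C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lang}]
For these $g$ and $N$, the complex Siegel modular variety is of general type
(see~\cite{Hu}). Plurigenera are upper semicontinuous in a smooth projective
family, so the same holds over~$K$. The curve $Y(N)$ is rational for $N\le5$, and
Theorem~\ref{thm:dense} applies.
\end{proof}

\section{Slope bounds for families of curves}\label{sec:curves}

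Throughout this section $X\to B$ is as in Theorem~\ref{thm:curves}. Put
$\ell:=2b-2$ and $\ell_+:=\max\{0,\ell\}$. Let $\pi\colon S\to X$ be the minimal
resolution, let $h\colon S\to B$ be the induced fibration, and let $f$ be the class
of a fiber. Write $\omega:=\omega_{S/B}=\pi^*\omega_{X/B}$.

Over a node $\nu$ of thickness $m$ lies a chain of $m-1$ curves of
self-intersection~$-2$. Let $Z_\nu$ be their sum, so that $Z_\nu^2=-2$, and put
$Z:=\sum_\nu Z_\nu$. With the negative of the intersection form, the chain spans
the root lattice $R_\nu$ of type $A_{m-1}$. The minimal norm of $R_\nu$ is $2$.
That of its dual $R_\nu^*$ is $1-\frac1m\ge\frac34$. For a Weil divisor $C$ on $X$,
we denote by $\pi^*C$ the $\QQ$-divisor over it that is orthogonal to all chains.

We use the Hodge index theorem in the following form. If a $\QQ$-divisor $P$ has
$P\cdot f=\epsilon\,(g-1)$, then $(P-\frac\epsilon2\omega)\cdot f=0$, and hence
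\begin{equation}\label{eq:hodge}
  P^2\le\epsilon\,P\cdot\omega-\frac{\epsilon^2}{4}\,\omega^2 .
\end{equation}

First we bound the number of nodes on a curve of small relative degree.

\begin{lemma}\label{lem:nodes}
Let $C\subset X$ be an irreducible curve of degree $r\le\frac{g-1}{4}$ over $B$,
where $r=0$ is allowed. The number $n_C$ of nodes on $C$ satisfies
\[
  n_C\le3\,\omega\cdot C+\tfrac43\,r\,\ell_+ .
\]
\end{lemma}

\begin{proof}
If $C$ is a component of a fiber, then $n_C\le\omega\cdot C+2$ by adjunction, and
$\omega\cdot C\ge1$ by stability. This settles the case $r=0$.

Otherwise, write $\pi^*C=\widetilde C+\sum_\nu\Psi_\nu$, where $\widetilde C$ is
the strict transform. Here $\Psi_\nu\in R_\nu^*$ is non-zero whenever $\nu\in C$.
Hence $(\pi^*C)^2\ge\widetilde C^2+\frac34n_C$. The arithmetic genus of
$\widetilde C$ is at least~$b$, even if $C\to B$ is inseparable. Adjunction gives
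\[
  \widetilde C^2+\omega\cdot C=2p_a(\widetilde C)-2-r\ell
  \ge(1-r)\,\ell\ge-r\,\ell_+ .
\]
On the other hand, $(\pi^*C)^2\le\frac14\,\omega\cdot C$ by~\eqref{eq:hodge}.
Together these yield $\frac34n_C\le\frac54\,\omega\cdot C+r\ell_+$.
\end{proof}

\begin{proposition}\label{prop:inequality}
We have $\omega^2\le16\,(g-1)^2\,\ell_++32\,n$.
\end{proposition}

\begin{proof}
The map $\Omega^1_S\to\omega$ has kernel $h^*\omega_B$. Its image is $\omega$ times
the ideal of the nodes of the fibers of~$h$. All these nodes lie on $Z$, so the
image contains $\omega(-Z)$. Take the preimage of $\omega(-Z)$ and twist it by
$h^*\omega_B^{-1}$. We obtain a vector bundle $V$ with an exact sequence
\[
  0\longrightarrow\cO_S\longrightarrow V\longrightarrow\cO_S(H)\longrightarrow0,
  \qquad H\equiv\omega-Z-\ell f .
\]
On the generic fiber this is the Kodaira--Spencer extension, which does not split.
We have
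\[
  c_1(V)^2-4c_2(V)=H^2=\omega^2-2n-4(g-1)\ell .
\]
If $H^2\le0$, we are done. Otherwise there is a sequence~\eqref{eq:bogomolov} with
$(M-D)\cdot f>0$. Among all sequences with this property, choose one with $e$
minimal.

We have $M+D\sim p^eH$, and so $M\cdot f>0$. The map $\cO(M)\to\cO(p^eH)$ is
therefore non-zero, and we may take $D$ to be effective. Since $c_2(V^{(e)})=0$,
\begin{equation}\label{eq:c2}
  D\cdot(p^eH-D)\le0 .
\end{equation}
Define $\epsilon$ by $D\cdot f=\epsilon\,p^e(g-1)$. Then
\begin{equation}\label{eq:gap}
  0<(M-D)\cdot f=p^e(2g-2)(1-\epsilon),
\end{equation}
so that $0\le\epsilon<1$. Write
\[
  p^{-e}D=P+\sum_\nu\Phi_\nu,\qquad
  P:=p^{-e}\pi^*\pi_*D,\qquad\Phi_\nu\in R_\nu\otimes\QQ .
\]
Note that $P\cdot\omega\ge0$, because $\omega$ is nef. Expanding~\eqref{eq:c2} and
applying~\eqref{eq:hodge}, we find
\begin{equation}\label{eq:key}
  (1-\epsilon)\,P\cdot\omega+\frac{\epsilon^2}{4}\,\omega^2
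  \le\epsilon\,(g-1)\,\ell+\sum_\nu\gamma_\nu,
  \qquad\gamma_\nu:=\Phi_\nu\cdot Z_\nu+\Phi_\nu^2 .
\end{equation}

\emph{The case $\epsilon\ge\frac14$.} We have
$\gamma_\nu=(\Phi_\nu+\frac12Z_\nu)^2+\frac12\le\frac12$. So~\eqref{eq:key} gives
$\omega^2\le16(g-1)\ell_++32n$.

\emph{The case $\epsilon<\frac14$.} We first show that $e=0$. Suppose that
$e\ge1$. By Cartier descent and the minimality of $e$, the canonical connection on
$V^{(e)}$ does not preserve $\cO(M)$. Its second fundamental form is then a
non-zero map $\cO(M-D)\to\Omega^1_S$. On a general fiber, $\Omega^1_S$ is an
extension of the canonical bundle by the trivial bundle. Hence
$(M-D)\cdot f\le2g-2$. By~\eqref{eq:gap} this forces
$\epsilon\ge1-p^{-e}\ge\frac12$, a contradiction.

So $e=0$. Put $r:=D\cdot f=\epsilon\,(g-1)$. Then $r\ge1$, for otherwise $\cO(M)$
would split the extension on the generic fiber.

Since $D$ is integral, $\Phi_\nu$ lies in $R_\nu^*$. It lies in $R_\nu$ if $\nu$ is
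not on $\pi_*D$. The integer $a:=\Phi_\nu\cdot Z_\nu$ satisfies
$a^2\le-2\Phi_\nu^2$ by the Cauchy--Schwarz inequality. Thus
$\gamma_\nu\le a-\frac12a^2\le0$ unless $a=1$. If $a=1$, then $\Phi_\nu\ne0$, and
the minimal norms of $R_\nu^*$ and $R_\nu$ apply. In all cases
\[
  \gamma_\nu\le\tfrac14\quad\text{if $\nu$ lies on $\pi_*D$,}
  \qquad\gamma_\nu\le0\quad\text{otherwise.}
\]
Each component of $\pi_*D$ has degree at most $r<\frac{g-1}{4}$ over~$B$. Summing
the bound of Lemma~\ref{lem:nodes} over these components gives
\[
  \sum_\nu\gamma_\nu\le\tfrac34\,P\cdot\omega+\tfrac13\,r\,\ell_+ .
\]
As $1-\epsilon>\frac34$, inequality~\eqref{eq:key} now yields
$\frac14\epsilon^2\omega^2\le\frac43r\ell_+$. Therefore
\[
  \omega^2\le\frac{16\,(g-1)^2}{3r}\,\ell_+\le16\,(g-1)^2\,\ell_+ .
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
The inequality is Proposition~\ref{prop:inequality}.

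For~(a), suppose that $b\le1$. Then $0<\omega^2\le32n$. So $n\ge1$, and
$\delta\le160\,n$ by~\eqref{eq:slope}. Hence some node has thickness at
most~$160$.

For~(b), take a non-zero section of $\lambda^a(-a\Delta)$ as in
Section~\ref{sec:stable}. By flat base change we may choose it over~$\ZZ$. After
dividing by a power of $p$, its reduction modulo $p$ is non-zero. Let $W$ be its
zero locus in $M_g$, which is a proper closed subset because $\overline{\cM}_g$ is
integral over~$K$. If the generic fiber lies outside $W$, then
$\deg\lambda\ge\delta$. By~\eqref{eq:slope} we get $\omega^2\ge11\delta\ge44n$.
Proposition~\ref{prop:inequality} then gives
\[
  0<\tfrac{3}{11}\,\omega^2\le\omega^2-32n\le16\,(g-1)^2\,\ell_+ .
\]
Hence $b\ge2$ and $\omega^2\le60\,(g-1)^2(2b-2)$.
\end{proof}

\end{document}
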